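\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bl}{\mathbf{l}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\,\mathrm{d}}
\newcommand{\meas}{\operatorname{meas}}

\title{Manin's conjecture for certain smooth cubic fivefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11D45, 11P55, 14G05}
\keywords{Cubic hypersurfaces, rational points, Manin's conjecture, circle method}

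\begin{document}

\begin{abstract}
We prove an asymptotic formula, with a power saving, for the number of rational points of
bounded height on each member of a family of smooth non-diagonal cubic hypersurfaces in
$\mathbb{P}^6$. The result is unconditional and confirms the predictions of Manin and Peyre.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $s \geq 5$ be an integer and let $X \subset \mathbb{P}^{s-1}$ be the hypersurface defined by
a nonsingular cubic form $F \in \Z[x_1, \dots, x_s]$. We write $|\cdot|$ for the maximum norm.
If $x \in X(\Q)$ is represented by a primitive vector $\bx \in \Z^s$, its anticanonical height is
$H(x) = |\bx|^{s-3}$, and we are interested in the quantity
\begin{equation*}
N_{X,H}(B) = \# \{ x \in X(\Q), \ H(x) \leq B \}.
\end{equation*}
Assume that $X(\Q) \neq \emptyset$. According to Manin's conjecture \cite{FMT}, possibly after
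discarding a thin set of points, we should have
\begin{equation}
\label{Manin}
N_{X,H}(B) = c B (1 + o(1)),
\end{equation}
where $c > 0$ is the constant described by Peyre \cite{Peyre}.

The natural tool here is the circle method. The form $F$ is expected to have about $B^{s-3}$
integral zeros of size $B$, whereas square-root cancellation on the minor arcs leads to an error
of size $B^{s/2}$. Hence $s = 7$ is the smallest number of variables that one can hope to handle
by bounding exponential sums in absolute value. It is a long-standing problem to reach this limit
for nonsingular forms.

For $s \geq 17$, the formula \eqref{Manin} is due to Birch \cite{Birch}. Smoothly weighted
versions have been obtained by Heath-Brown \cite{HB} for $s \geq 10$ and by Hooley
\cite{Hooley9} for $s = 9$. For $s = 8$, Vaughan \cite{Vaughan8} has dealt with sums of cubes,
saving a power of a logarithm, and Hooley \cite{Hooley8} has treated general nonsingular forms
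under a Riemann hypothesis for Hasse--Weil $L$-functions.

For $s \leq 7$, two classes of forms have been studied. The first consists of singular forms with
a multiplicative or linear structure, as in the works of Birch, Davenport and Lewis \cite{BDL},
of Verma \cite{Verma}, and of Browning, Munshi and Wang \cite{BMW}. The second consists of
diagonal forms. Those in seven variables have nontrivial zeros by a theorem of Baker
\cite{Baker}, but the inequalities of Weyl and Hua only bound the minor arcs by
$B^{17/4 + \eps}$, against a main term of size $B^4$. Asymptotic formulae for them rest on
stronger sixth moment estimates for cubes, such as the one derived by Hooley \cite{HooleyW} from
a Riemann hypothesis. We refer to the recent preprint \cite{Bundle} for an application of a sixth
moment estimate to diagonal forms with seven terms, and to Wang \cite{WangR} for a conditional
treatment of six cubes. To our knowledge, \eqref{Manin} has not been proved for any nonsingular
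form in at most seven variables which is not diagonalizable over $\C$.

The purpose of this article is to do so for a family of forms in seven variables, without any
unproved hypothesis. Let $\phi \in \Z[u,v]$ be a binary cubic form, let
$a_1, a_2, a_3, b_1, b_2, b_3$ be integers, and set
\begin{align*}
G(u,v,y,z) & = \phi(u,v) + b_1 v y^2 + b_2 y^3 + b_3 y z^2, \\
F(\bx) & = a_1 x_1^3 + a_2 x_2^3 + a_3 x_3^3 + G(x_4, x_5, x_6, x_7).
\end{align*}
Writing $\phi_u = \partial \phi / \partial u$, we assume throughout that
\begin{equation}
\label{hypothesis}
F \text{ is nonsingular}, \qquad b_1 \neq 0, \qquad \operatorname{disc}(\phi_u) \neq 0.
\end{equation}
The first condition implies that $G$ is nonsingular and that $a_1 a_2 a_3 b_3 \neq 0$. An example is
\begin{equation*}
F(\bx) = x_1^3 + x_2^3 + x_3^3 + x_4^3 + x_4 x_5^2 + x_5 x_6^2 + x_6 x_7^2.
\end{equation*}

We shall prove the following theorem.

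\begin{theorem}
\label{Theorem Manin}
Let $X \subset \mathbb{P}^6$ be defined by a form $F$ as above, satisfying \eqref{hypothesis}. Then
\begin{equation*}
N_{X,H}(B) = c B + O(B^{1 - 1/3200}),
\end{equation*}
where $c > 0$ is Peyre's constant.
\end{theorem}

This is deduced from a result on the representation of arbitrary integers. Let $r(n;B)$ be the
number of $\bx \in \Z^7$ such that $|\bx| \leq B$ and $F(\bx) = n$. We set $e(t) = e^{2 \pi i t}$ and
\begin{align*}
\mathcal{S}(q,a) & = q^{-7} \sum_{\bx \bmod q} e(a F(\bx)/q), &
\mathfrak{S}(n) & = \sum_{q \geq 1} \ \sideset{}{^*}\sum_{a \bmod q} \mathcal{S}(q,a) e(-an/q), \\
I(\gamma) & = \int_{[-1,1]^7} e(\gamma F(\bx)) \D \bx, &
\mathfrak{J}(t) & = \int_{\R} I(\gamma) e(- \gamma t) \D \gamma,
\end{align*}
where the star restricts the sum to invertible classes.

\begin{theorem}
\label{Theorem HL}
Under the assumption \eqref{hypothesis}, $\mathfrak{S}(n)$ and $\mathfrak{J}(t)$ converge absolutely
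and, uniformly for $n \in \Z$ and $B \geq 1$, we have
\begin{equation*}
r(n;B) = \mathfrak{S}(n) \mathfrak{J}(n/B^3) B^4 + O(B^{4 - 1/800}).
\end{equation*}
\end{theorem}

We have not tried to optimize the exponents. Our forms are of course special, and the case of a
general smooth cubic fivefold remains open. However, none of them is diagonalizable over $\C$.
Indeed, by \eqref{hypothesis}, both $\phi_{uu}$ and the Hessian $h_{\phi}$ of $\phi$ are nonzero, and
the Hessian of $F$ is a nonzero multiple of
\begin{equation*}
x_1 x_2 x_3 \left( h_{\phi} (b_1 v y + 3 b_2 y^2 - b_3 z^2) - 2 b_1^2 y^3 \phi_{uu} \right).
\end{equation*}
If the last factor were a product of linear forms, the two of them not involving $z$ would have
product proportional to $h_{\phi}$. This is impossible as $h_{\phi}$ does not divide $y^3 \phi_{uu}$.

Let us describe the argument. Let $S(\alpha)$ be the exponential sum attached to $G$. On the minor
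arcs, the three cubes only enter through their fourth moment, so we have to show that $S(\alpha)$
is smaller than $B^{5/2}$ by a power of $B$ in the $L^4$ norm. We interpolate between two
estimates, neither of which is sufficient by itself.

The first one, proved in section \ref{Section sixth}, bounds the $L^6$ norm of $S(\alpha)$ on the
minor arcs by $B^{5/2 + \eps}$. We view $S(\alpha)$ as a bilinear form with kernel
$e(\alpha b_1 v y^2)$, which yields square-root cancellation in three of the four variables. The
danger is that the points $\alpha y^2$ might cluster modulo $1$ precisely for those $y$ at which the
Gauss sum over $z$ is large. Lemma \ref{key lemma} shows that this is rare, by reducing the question
to a ternary linear equation.

The second one, proved in section \ref{Section second}, bounds the $L^2$ norm of a smoothed version
of $S(\alpha)$ by $B^{5/2 - 1/30}$, but only after a set of measure $O(B^{-1/10 + \eps})$ has been
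removed. Since we may discard such a set, we are free to approximate $\alpha$ by fractions whose
denominators have three prime factors of prescribed sizes. Two of these primes are then handled by
an elementary large sieve inequality. The discarded set is controlled by the first estimate.

The use of a restricted set of denominators is due to Jutila \cite{Jutila}, and the advantage of
choosing them factorable was pointed out by Munshi \cite{Munshi}. The idea that a large sieve
inequality can replace the Riemann hypothesis in the study of cubic forms is due to Wang
\cite{WangLS}, who also suggested combining it with Jutila's method. The inequality required in
\cite{WangLS} is conjectural, whereas we only need a much shorter range of moduli.

In what follows, $\|t\|$ is the distance from $t$ to the nearest integer, and $B \geq 2$ is real.
The number $\eps > 0$ is arbitrarily small and may change from line to line. Implied constants may
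depend on $F$ and $\eps$. We use the divisor bound $\tau(m) \ll m^{\eps}$ freely, and we set
$\widehat{W}(\xi) = \int W(\bz) e(- \xi \cdot \bz) \D \bz$.

\section{Geometry of numbers}

\label{Section geometry}

For $\alpha \in \R$, we define
\begin{equation*}
\HH = \HH(\alpha) = \min_{q \geq 1} \max \{ q, B^3 \| q \alpha \| \}, \qquad
\Lambda = \Lambda(\alpha) = B + \frac{B^2}{\HH(\alpha)}.
\end{equation*}
For $T \geq 1$, we clearly have
\begin{equation}
\label{measure}
\meas \{ \alpha \in [0,1], \ \HH(\alpha) \leq T \} \leq 2 T^2 B^{-3}.
\end{equation}
We start with a standard lattice point estimate.

\begin{lemma}
\label{lattice lemma}
Let $\kappa \geq 1$ be fixed and let $0 < \rho \leq \kappa$. The number of $m \in \Z_{\neq 0}$ such
that $|m| \leq \rho B^2$ and $\| \alpha m \| \leq \rho / B$ is $O(\rho \Lambda)$. Moreover,
\begin{equation*}
\sum_{|m| \leq \kappa B^2} \min \{ B, \| \alpha m \|^{-1} \} \ll B \Lambda \log B.
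\end{equation*}
\end{lemma}

\begin{proof}
The vectors $(m, B^3(\alpha m - l))$, for $(m,l) \in \Z^2$, form a lattice of determinant $B^3$. Its
first minimum is at most $B^{3/2}$, so it is attained with $m \neq 0$ and is equal to $\HH$. This
lattice thus has $O(T^2/B^3 + T/\HH)$ nonzero points of norm at most $T$, and the choice
$T = \rho B^2$ gives the first claim. By taking differences, we see that any arc of length $1/B$ in
$\R/\Z$ contains $\alpha m$ for $O(\Lambda)$ integers $|m| \leq \kappa B^2$. The second claim follows.
\end{proof}

Now let $R$, $D$ and $Y$ be such that
\begin{equation}
\label{ranges}
1 \leq D \leq R \leq 2B, \qquad 1 \leq Y \leq 4B.
\end{equation}
Let $\YY(\alpha)$ be the set of integers $y \in (Y/2, Y]$ for which there exist coprime integers $l$
and $h$ satisfying
\begin{equation*}
D/2 < h \leq D, \qquad |\alpha y h - l| \leq R/B^2.
\end{equation*}
Let also $P(\alpha) = P_{R,D,Y}(\alpha)$ be the number of pairs $(y,y')$ of distinct elements of
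$\YY(\alpha)$ such that $\| \alpha (y^2 - y'^2) \| \leq 1/B$. Applying lemma \ref{lattice lemma} to
$m = yh$ with $\rho = 4R/B$, and then to $m = y^2 - y'^2$ with $\rho = 16$, we get
\begin{equation}
\label{pointwise}
\# \YY(\alpha) \ll B^{-1 + \eps} R \Lambda, \qquad P(\alpha) \ll B^{\eps} \Lambda.
\end{equation}
We also have $P(\alpha) \leq (\# \YY(\alpha))^2$. The geometric mean of our two bounds for
$P(\alpha)$ gives
\begin{equation}
\label{pointwise 2}
P(\alpha) \ll B^{-1 + \eps} R \Lambda^{3/2}.
\end{equation}

The next lemma shows that $P(\alpha)$ is much smaller on average. It is the main ingredient of the
sixth moment estimate.

\begin{lemma}
\label{key lemma}
For $R$, $D$ and $Y$ satisfying \eqref{ranges}, we have
\begin{equation*}
\int_0^1 P(\alpha) \D \alpha \ll B^{\eps} \left( \frac{R^3}{B^2} + \frac{R}{B} \right).
\end{equation*}
\end{lemma}

\begin{proof}
Given distinct integers $y, y' \in (Y/2, Y]$ and integers $h, h' \in (D/2, D]$, we set
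\begin{equation*}
\bm = (m_1, m_2, m_3) = (y h, y' h', y^2 - y'^2).
\end{equation*}
We say that $\bl \in \Z^3$ is admissible if $\gcd(l_1, h) = \gcd(l_2, h') = 1$ and if, for some
$\alpha \in \R$,
\begin{equation}
\label{three conditions}
|\alpha m_1 - l_1| \leq R/B^2, \qquad |\alpha m_2 - l_2| \leq R/B^2, \qquad
|\alpha m_3 - l_3| \leq 1/B.
\end{equation}
Replacing $\alpha$ by $\alpha + 1$ amounts to replacing $\bl$ by $\bl + \bm$, and the first inequality
confines $\alpha$ to an interval of length $2R/(B^2 y h)$. Therefore,
\begin{equation}
\label{reduction}
\int_0^1 P(\alpha) \D \alpha \ll \frac{R}{B^2 Y D} \, \mathcal{T},
\end{equation}
where $\mathcal{T}$ is the number of tuples $(y, y', h, h', \bl \bmod \Z \bm)$ with $\bl$ admissible.

Let $g = \gcd(m_1, m_2, m_3)$ and let $\bk \in \Z^3$ be the cross product of $\bm/g$ and $\bl$. Given
$\bm$ and $\bk$, the vector $\bl$ is determined modulo $\Z \bm/g$, so it lies in at most $g$ classes
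modulo $\Z \bm$. Since $g \mid y^2 - y'^2$, there are $O(B^{\eps})$ values of $g$ for each pair
$(y,y')$. We have $g \bk = \bm \times (\bl - \alpha \bm)$. Setting $U = DR/B$, we deduce from
\eqref{ranges} and \eqref{three conditions} that
\begin{equation}
\label{size k}
g k_3 \ll \frac{Y D R}{B^2} \ll U, \qquad
g k_1 h \ll D \left( \frac{Y D}{B} + \frac{Y^2 R}{B^2} \right) \ll Y U.
\end{equation}
In addition, the equation $\bk \cdot \bm = 0$ can be written as
\begin{equation}
\label{linear equation}
y (k_1 h + k_3 y) = y' (k_3 y' - k_2 h').
\end{equation}
We distinguish three cases.

First, assume that $k_1 k_2 \neq 0$, and let $d = \gcd(y,y')$. By \eqref{linear equation}, there is an
integer $t$ such that
\begin{equation*}
k_1 h = t y'/d - k_3 y, \qquad k_2 h' = k_3 y' - t y/d,
\end{equation*}
and \eqref{size k} gives $g t \ll d U$. As $(k_3, t) \neq (0,0)$, the number of such pairs is
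$O(d U^2/g^2 + d U/g)$ for given $y$, $y'$ and $g$. Each pair determines the nonzero integers $k_1 h$
and $k_2 h'$, which leaves $O(B^{\eps})$ possibilities for $(k_1, h, k_2, h')$. Taking into account the
$g$ classes for $\bl$, the contribution of this case to $\mathcal{T}$ is
\begin{equation*}
\ll B^{\eps} (U^2 + U) \sum_{y, y' \leq Y} \gcd(y,y') \ll B^{\eps} Y^2 D U,
\end{equation*}
where we have used the inequality $U \leq 2D$.

Next, assume that $k_1 k_2 = 0$ and $\bk \neq \mathbf{0}$. Exchanging $(y,h)$ and $(y',h')$ if
necessary, we may take $k_1 = 0$. Then $k_2 h' y' = - k_3 (y^2 - y'^2)$, so that $k_2 k_3 \neq 0$. For
given $y$, $y'$ and $g$, there are $O(U/g)$ choices for $k_3$, then $O(B^{\eps})$ choices for
$(k_2, h')$, and at most $D$ choices for $h$. This case also contributes $O(B^{\eps} Y^2 D U)$.

Finally, assume that $\bk = \mathbf{0}$. Modulo $\Z \bm$, we have $\bl = (a/q) \bm$ for a reduced
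fraction $a/q \in [0,1)$, and $q \mid y^2 - y'^2$. The fraction $l_1/h = a y/q$ is reduced, so
$h = q/\gcd(q,y)$, and similarly $h' = q/\gcd(q,y')$. The whole tuple is thus determined by
$(y, y', q, a)$. Since $\gcd(q,y)$ divides $y'^2$, we have $q \leq D \gcd(y, y'^2)$. Writing
$\gcd(y, y'^2) = d_1 d_2^2$ with $d_1$ squarefree, so that $d_1 d_2 \mid y'$, we see that this case
contributes
\begin{equation*}
\ll B^{\eps} D \sum_{y, y' \leq Y} \gcd(y, y'^2) \ll
B^{\eps} D \sum_{d_1, d_2 \leq Y} \frac{Y^2}{d_1 d_2} \ll B^{\eps} Y^2 D.
\end{equation*}

We have shown that $\mathcal{T} \ll B^{\eps} Y^2 D (U + 1)$. As $Y \leq 4B$ and $U \leq R^2/B$, the
lemma follows from \eqref{reduction}.
\end{proof}

\section{The sixth moment}

\label{Section sixth}

We recall a classical estimate, which follows from \cite[Theorems $4.1$ and $4.2$]{VaughanBook} and
from the bound $\int_0^x e(\beta t^k) \D t \ll \min \{ x, |\beta|^{-1/k} \}$.

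\begin{lemma}
\label{Vaughan lemma}
Let $k \in \{2, 3\}$ and $b \in \Z_{\neq 0}$ be fixed. Let $\gamma \in \R$, let $a$ and $q \geq 1$ be
coprime integers, and set $r = \max \{ q, B^k |q \gamma - a| \}$. For any interval
$J \subset [-2B, 2B]$, we have
\begin{equation*}
\sum_{x \in J \cap \Z} e(b \gamma x^k) \ll B r^{-1/k} + r^{1/2 + \eps}.
\end{equation*}
\end{lemma}

Our minor arcs are
\begin{equation*}
\mathfrak{m} = \{ \alpha \in [0,1], \ \HH(\alpha) > B \}.
\end{equation*}

\begin{lemma}
\label{sixth lemma}
Let $J_1, \dots, J_4 \subset [-2B, 2B]$ be intervals and let $S(\alpha)$ be the sum of
$e(\alpha G(u,v,y,z))$ over the integral points of $J_1 \times \dots \times J_4$. If
$\HH(\alpha) \leq B$ then
\begin{equation}
\label{S pointwise}
S(\alpha) \ll B^{4 + \eps} \HH(\alpha)^{-5/4}.
\end{equation}
Furthermore, we have
\begin{equation}
\label{S moments}
\int_{\mathfrak{m}} |S(\alpha)|^6 \D \alpha \ll B^{15 + \eps}, \qquad
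\int_0^1 |S(\alpha)|^2 \D \alpha \ll B^{5 + \eps}.
\end{equation}
\end{lemma}

\begin{proof}
We write
\begin{equation*}
S(\alpha) = \sum_{v \in J_2} \sum_{y \in J_3} A(v) \theta(y) e(\alpha b_1 v y^2),
\end{equation*}
where
\begin{equation*}
A(v) = \sum_{u \in J_1} e(\alpha \phi(u,v)), \qquad
\theta(y) = e(\alpha b_2 y^3) \sum_{z \in J_4} e(\alpha b_3 y z^2).
\end{equation*}

We begin with $A$. We have $\sum_{v \in J_2} |A(v)|^2 = \sum_{|j| \leq 4B} T_j$, where $T_j$ is the sum
of $e(\alpha (\phi(u+j,v) - \phi(u,v)))$ over the integral points of a rectangle. The phase has degree
at most two in $(u,v)$, and its quadratic part is $\alpha j \phi_u(u,v)$. Differencing once more, we get
\begin{equation*}
|T_j|^2 \ll \sum_{\substack{\mathbf{w} \in \Z^2 \\ |\mathbf{w}| \leq 4B}}
\min \{ B, \| \alpha j \phi_{uu}(\mathbf{w}) \|^{-1} \}
\min \{ B, \| \alpha j \phi_{uv}(\mathbf{w}) \|^{-1} \}.
\end{equation*}
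The linear forms $\phi_{uu}$ and $\phi_{uv}$ are independent by \eqref{hypothesis}. Hence
$T_j \ll \sum_{|k| \leq \kappa B} \min \{ B, \| \alpha j k \|^{-1} \}$ for some $\kappa$ depending on
$\phi$. The terms with $jk = 0$ contribute $O(B^2)$ in total. Applying lemma \ref{lattice lemma} to
$m = jk$ for the other terms, we obtain
\begin{equation}
\label{norm A}
\sum_{v \in J_2} |A(v)|^2 \ll B^{1 + \eps} \Lambda.
\end{equation}
In particular, the terms with $y = 0$ contribute $O(B^{2 + \eps} \Lambda^{1/2})$ to $S(\alpha)$.

For each $y \neq 0$, Dirichlet's theorem allows us to choose coprime integers $l$ and $h$ such that
$1 \leq h \leq B$ and $\big| \alpha |y| h - l \big| \leq 1/B$. Let $R$, $D$ and $Y$ be the least powers
of $2$ which are respectively at least $\max \{ h, B^2 \big| \alpha |y| h - l \big| \}$, $h$ and $|y|$.
They satisfy \eqref{ranges}, and they divide the nonzero $y \in J_3$ into $O((\log B)^3)$ classes. If
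$y$ belongs to the class $\mathcal{C}$ attached to $(R,D,Y)$, then $|y| \in \YY(\alpha)$, and
lemma \ref{Vaughan lemma} gives $|\theta(y)|^2 \ll B^{2 + \eps}/R$.

Let $\psi \geq 0$ be a fixed Schwartz function such that $\psi \geq 1$ on $[-2|b_1|, 2|b_1|]$ and
$\widehat{\psi}$ is supported in $[-1,1]$. By Poisson summation, $\sum_{m \in \Z} \psi(m/B) e(m t)$ is
$O(B)$, and it vanishes if $\| t \| > 1/B$. Since $b_1 \neq 0$, we find that
\begin{align*}
\sum_{v \in J_2} \bigg| \sum_{y \in \mathcal{C}} \theta(y) e(\alpha b_1 v y^2) \bigg|^2
& \leq \sum_{m \in \Z} \psi(m/B) \bigg| \sum_{y \in \mathcal{C}} \theta(y) e(\alpha m y^2) \bigg|^2 \\
& \ll \frac{B^{3 + \eps}}{R} \left( \# \YY(\alpha) + P(\alpha) \right).
\end{align*}
We combine this with \eqref{norm A} by the Cauchy--Schwarz inequality, and we use the first bound in
\eqref{pointwise}. Recalling that $\Lambda \geq B$, we arrive at
\begin{equation}
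\label{main inequality}
|S(\alpha)|^2 \ll B^{3 + \eps} \Lambda^2 +
B^{4 + \eps} \Lambda \sum_{R, D, Y} \frac{P_{R,D,Y}(\alpha)}{R},
\end{equation}
where the sum is over the powers of $2$ satisfying \eqref{ranges}.

Inserting \eqref{pointwise 2} gives $|S(\alpha)|^2 \ll B^{3 + \eps} \Lambda^{5/2}$. If $\HH \leq B$ then
$\Lambda \leq 2 B^2/\HH$, and \eqref{S pointwise} follows.

On $\mathfrak{m}$ we have $\Lambda \leq 2B$, so \eqref{pointwise} and \eqref{pointwise 2} show that
$P(\alpha)/R \ll B^{\eps} \min \{ B/R, B^{1/2} \}$. Lemma \ref{key lemma} therefore yields
\begin{equation*}
\int_{\mathfrak{m}} \left( \frac{P(\alpha)}{R} \right)^3 \D \alpha \ll
B^{\eps} \min \left\{ \frac{B^2}{R^2}, B \right\} \left( \frac{R^2}{B^2} + \frac1{B} \right) \ll B^{\eps}.
\end{equation*}
Cubing \eqref{main inequality} and integrating, we get the first bound in \eqref{S moments}. For the
second one, we use H\"older's inequality on $\mathfrak{m}$, and we use \eqref{S pointwise} and
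\eqref{measure} in dyadic ranges of $\HH$ on the complement.
\end{proof}

\section{The second moment}

\label{Section second}

In this section we go below the exponent $5/2$, outside a small set. We work with the nonsingular
cubic form in eight variables
\begin{equation*}
K(\bz) = G(\bx) - G(\bx'), \qquad \bz = (\bx, \bx'),
\end{equation*}
where $\bx$ and $\bx'$ now have four coordinates each.

\subsection{The dual form}

Let $K^*$ be an integral form defining the dual of the hypersurface $K = 0$ in $\mathbb{P}^7$. Its
complex zeros are exactly the vectors $\nabla K(\bz)$ with $K(\bz) = 0$. To count its integral zeros,
we need two known results. The first is Cohen's quantitative form of Hilbert's irreducibility theorem
\cite{Cohen} (see also \cite[Chapter $13$]{Serre}).

\begin{lemma}
\label{Cohen lemma}
Let $\chi \in \Q[d_1, \dots, d_4][T]$ be monic in $T$ and irreducible. For $C \geq 2$, there are
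$O_{\chi}(C^{7/2} \log C)$ vectors $\bd \in \Z^4$ such that $|\bd| \leq C$ and $\chi(\bd, T)$ is
reducible over $\Q$.
\end{lemma}

The second is a special case of a theorem of Pila \cite{Pila}.

\begin{lemma}
\label{Pila lemma}
An irreducible hypersurface of degree $\delta$ in $\C^4$ contains $O(C^{2 + 1/\delta + \eps})$ integral
points of norm at most $C$, where $C \geq 1$ and the implied constant depends only on $\delta$ and $\eps$.
\end{lemma}

Pila's theorem is only needed here for hypersurfaces defined over $\Q$. In the other case, the integral
points lie in a subvariety of dimension at most $2$ and of bounded degree, so their number is $O(C^2)$.

\begin{lemma}
\label{dual lemma}
For $C \geq 2$, there are $O(C^{67/12 + \eps})$ vectors $\bc \in \Z^8$ such that $|\bc| \leq C$ and
$K^*(\bc) = 0$.
\end{lemma}

\begin{proof}
The quadratic forms $d_i = \partial G/\partial x_i$ have no common nontrivial zero. Hence $\Q[\bx]$ is a
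free module of rank $16$ over the polynomial ring $\Q[\bd]$. Any homogeneous lift of a basis of
$\Q[\bx]/(d_1, \dots, d_4)$ is a basis of this module, so we may choose one which contains
$x_1, \dots, x_4$. Let $\chi(\bd, T)$ be the characteristic polynomial of the multiplication by $G$. For
$\bd \in \C^4$, its roots are the values of $G$ at the solutions of $\nabla G(\bx) = \bd$.

We first check that $\chi$ is irreducible. Differentiating Euler's identity $3G = \sum_i d_i x_i$ and
subtracting $\mathrm{d} G = \sum_i d_i \D x_i$, we get
\begin{equation}
\label{Legendre}
x_i = 2 \frac{\partial G}{\partial d_i},
\end{equation}
where $G$ is viewed as an algebraic function of $\bd$. The derivations $\partial/\partial d_i$ preserve
the field $\Q(\bd, G)$, so this field is $\Q(\bx)$. Thus $G$ has degree $16$ over $\Q(\bd)$, as required.

If $K^*(\bd, -\bd') = 0$, then there are $\bx, \bx' \in \C^4$ such that $\nabla G(\bx) = \bd$,
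$\nabla G(\bx') = \bd'$ and $G(\bx) = G(\bx')$. In other words, $\chi(\bd, T)$ and $\chi(\bd', T)$ have a
common root. We fix $\bd \in \Z^4$ and we count the possible $\bd' \in \Z^4$.

Assume first that $\chi(\bd, T)$ is irreducible over $\Q$. Then $\bd'$ belongs to the algebraic set
\begin{equation*}
V = \{ \bd' \in \C^4, \ \chi(\bd', T) = \chi(\bd, T) \}.
\end{equation*}
At any point $\bd'$ of $V$, the polynomial $\chi(\bd', T)$ is separable, so the fibre of $\nabla G$ above
$\bd'$ is reduced and consists of $16$ points $\bx^{(j)}$. These points span $\C^4$, because
$x_1, \dots, x_4$ are linearly independent in the algebra of the fibre. They extend to analytic
functions in a neighbourhood of $\bd'$ and, by \eqref{Legendre}, the gradient of $G(\bx^{(j)})$ is
$\bx^{(j)}/2$. The map $(G(\bx^{(j)}))_{j \leq 16}$ is therefore an immersion at $\bd'$. As it is locally
constant on $V$, the point $\bd'$ is isolated in $V$. By B\'ezout's theorem, $\# V \ll 1$, and this case
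contributes $O(C^4)$.

Assume now that $\chi(\bd, T)$ is reducible. Then $\bd'$ lies in the image of $\{ G = t \}$ under
$\nabla G$, for one of the roots $t$ of $\chi(\bd, T)$. If $t = 0$, this image is the cone over the dual
of the smooth cubic surface $G = 0$. If $t \neq 0$, it is an affine chart of the dual of the smooth cubic
threefold $G(\bx) = t x_0^3$. It is thus an irreducible hypersurface of degree $12$ or $24$. By
lemmas \ref{Cohen lemma} and \ref{Pila lemma}, this case contributes $O(C^{7/2 + 25/12 + \eps})$, which
is the stated bound.
\end{proof}

\subsection{A large sieve inequality}

Let $c_q(m) = \sum^*_{a \bmod q} e(am/q)$ be the Ramanujan sum. For $\bc \in \Z^8$, we set
\begin{equation*}
\lambda_{\bc}(q) = q^{-9/2} \sum_{\bz \bmod q} c_q(K(\bz)) e(\bc \cdot \bz/q).
\end{equation*}
The quantity $c_q(K(\bz))$ is unchanged when $\bz$ is multiplied by a unit modulo $q$. Hence
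$\lambda_{\bc}(q)$ is real and, by the Chinese remainder theorem, it is a multiplicative function of $q$.
The next lemma goes back to Heath-Brown \cite{HB}, and we recall how it follows from the work of Deligne.

\begin{lemma}
\label{Deligne lemma}
Let $p$ be a sufficiently large prime. We have $\lambda_{\bc}(p) \ll p^{1/2}$, and
$\lambda_{\bc}(p) \ll 1$ if $p \nmid K^*(\bc)$.
\end{lemma}

\begin{proof}
The form $K$ is nonsingular modulo $p$. For $p \nmid a$, the sum of
$e((a K(\bz) + \bc \cdot \bz)/p)$ over $\bz \bmod p$ is thus at most $2^8 p^4$ in modulus, by
\cite[Th\'eor\`eme $8.4$]{Deligne}. This gives the first bound. Now assume that $p \nmid K^*(\bc)$. Let
$n_0$ and $n_1$ be the numbers of $\mathbb{F}_p$-points on the projective varieties $K = 0$ and
$K = \bc \cdot \bz = 0$. Summing along lines through the origin, we get
\begin{equation*}
p^{9/2} \lambda_{\bc}(p) = p (1 + p n_1 - n_0).
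\end{equation*}
Since $K$ divides $K^*(\nabla K)$, the second variety is also smooth. By
\cite[Th\'eor\`eme $8.1$]{Deligne}, we have $n_0 = 1 + p + \dots + p^6 + O(p^3)$ and
$n_1 = 1 + p + \dots + p^5 + O(p^{5/2})$, and the second bound follows.
\end{proof}

\begin{lemma}
\label{sieve lemma}
Let $C$ be sufficiently large and let $\xi_p$ be complex numbers of modulus at most $1$. We have
\begin{equation*}
\sum_{|\bc| \leq C} \bigg| \sum_{C < p \leq 4C} \xi_p \lambda_{\bc}(p) \bigg|^2 \ll C^9.
\end{equation*}
\end{lemma}

\begin{proof}
Let $\Psi \geq 0$ be a fixed Schwartz function on $\R^8$ such that $\Psi \geq 1$ on $[-1,1]^8$ and
$\widehat{\Psi}$ is supported in $[-1,1]^8$. We insert the weight $\Psi(\bc/C)$, sum over all
$\bc \in \Z^8$, and expand the square.

Since $p > C$ and $K$ has $O(p^7)$ zeros modulo $p$, Parseval's identity gives
\begin{equation*}
\sum_{\bc \in \Z^8} \Psi(\bc/C) \lambda_{\bc}(p)^2 \ll \sum_{\bc \bmod p} \lambda_{\bc}(p)^2 =
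\frac1{p} \sum_{\bz \bmod p} c_p(K(\bz))^2 \ll p^8.
\end{equation*}
The diagonal terms thus contribute $O(C^9)$. For $p \neq p'$, Poisson summation yields
\begin{equation*}
\sum_{\bc \in \Z^8} \Psi(\bc/C) \lambda_{\bc}(p p') =
\frac{C^8}{(p p')^{9/2}} \sum_{\bz \in \Z^8} c_p(K(\bz)) c_{p'}(K(\bz))
\widehat{\Psi} \left( - \frac{C \bz}{p p'} \right).
\end{equation*}
The other terms therefore contribute
\begin{equation*}
\ll \frac1{C} \sum_{|\bz| \leq 16 C} \bigg( \sum_{C < p \leq 4C} |c_p(K(\bz))| \bigg)^2.
\end{equation*}
If $K(\bz) \neq 0$, then $K(\bz)$ has $O(1)$ prime factors larger than $C$, so the inner sum is $O(C)$.
If $K(\bz) = 0$, the inner sum is $O(C^2)$, and there are $O(C^6)$ such $\bz$ by the second bound in
\eqref{S moments} with $B = 8C$. In both cases the contribution is $O(C^9)$.
\end{proof}

\subsection{Proof of the second moment estimate}

From now on, $B$ is large and $Z = B^{1/400}$. We choose two smooth even functions
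$\omega_{\pm} : \R \to [0,1]$, nonincreasing on $[0, \infty)$, such that
$\omega_{\pm}^{(j)} \ll_j Z^j$ for all $j \geq 0$ and
\begin{equation*}
\mathbf{1}_{[-1 + 1/Z, 1 - 1/Z]} \leq \omega_- \leq \mathbf{1}_{[-1,1]} \leq \omega_+ \leq
\mathbf{1}_{[-1 - 1/Z, 1 + 1/Z]}.
\end{equation*}
For $\omega \in \{ \omega_-, \omega_+ \}$, we set $w(\bx) = \omega(x_1) \cdots \omega(x_4)$ and
\begin{equation*}
S_{\omega}(\alpha) = \sum_{\bx \in \Z^4} w(\bx/B) e(\alpha G(\bx)).
\end{equation*}
Since $\omega = \int_0^1 \mathbf{1}_{\{ \omega > t \}} \D t$, the function $w$ is an average of indicator
functions of boxes in $[-2,2]^4$. The bounds of lemma \ref{sixth lemma} thus hold for $S_{\omega}$.

\begin{lemma}
\label{second lemma}
There is a set $\mathcal{E} \subset [0,1]$ of measure $O(B^{-1/10 + \eps})$ such that
\begin{equation*}
\int_{[0,1] \setminus \mathcal{E}} |S_{\omega}(\alpha)|^2 \D \alpha \ll B^{5 - 1/15}.
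\end{equation*}
\end{lemma}

\begin{proof}
We set
\begin{equation*}
Q = B^{31/20}, \qquad C = Z^2 Q/B = B^{111/200}, \qquad M = Q/C^2 = B^{11/25}.
\end{equation*}
Let $\mathcal{Q}$ be the set of products $p_1 p_2 p_3$ of primes such that $C < p_1 \leq 2C < p_2 \leq 4C$
and $M < p_3 \leq 2M$. These three ranges are disjoint, $\mathcal{Q} \subset [Q, 16Q]$, and
\begin{equation*}
L = \sum_{q \in \mathcal{Q}} \varphi(q) \gg Q^2 (\log B)^{-3}.
\end{equation*}

We define $\mathcal{E}$ by Jutila's argument \cite{Jutila}. Let $\nu(\alpha)$ be the number of reduced
fractions $a/q \in [0,1)$ such that $q \in \mathcal{Q}$ and $\| \alpha - a/q \| \leq B^{-3}$. The mean value
of $\nu$ is $2 L B^{-3}$. As $|c_q(m)| \leq \gcd(q,m)$, its Fourier coefficient at $m \neq 0$ is
\begin{equation*}
\frac{\sin(2 \pi m B^{-3})}{\pi m} \sum_{q \in \mathcal{Q}} c_q(m) \ll
Q \tau(|m|) \min \{ B^{-3}, |m|^{-1} \}.
\end{equation*}
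The variance of $\nu$ is thus $O(Q^2 B^{-3 + \eps})$. Let $\mathcal{E}$ be the set of $\alpha \in [0,1]$ such
that $\nu(\alpha) < L B^{-3}$. By Chebyshev's inequality, we have
$\meas (\mathcal{E}) \ll Q^2 B^{3 + \eps} L^{-2} \ll B^{-1/10 + \eps}$. Moreover,
\begin{equation}
\label{Jutila}
\int_{[0,1] \setminus \mathcal{E}} |S_{\omega}(\alpha)|^2 \D \alpha \leq
\frac{B^3}{L} \int_0^1 \nu(\alpha) |S_{\omega}(\alpha)|^2 \D \alpha \leq
\frac{2}{L} \sup_{|\beta| \leq B^{-3}} \mathcal{N}(\beta),
\end{equation}
where
\begin{equation*}
\mathcal{N}(\beta) = \sum_{q \in \mathcal{Q}} \ \sideset{}{^*}\sum_{a \bmod q} |S_{\omega}(a/q + \beta)|^2.
\end{equation*}

Let us fix $|\beta| \leq B^{-3}$ and set $W(\bz) = w(\bx) w(\bx') e(\beta B^3 K(\bz))$. Expanding the square
and applying Poisson summation in each residue class modulo $q$, we get
\begin{equation*}
\mathcal{N}(\beta) = \sum_{q \in \mathcal{Q}} \sum_{\bz \in \Z^8} W(\bz/B) c_q(K(\bz)) =
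B^8 \sum_{\bc \in \Z^8} \sum_{q \in \mathcal{Q}} q^{-7/2} \lambda_{\bc}(q) \widehat{W}(B \bc/q).
\end{equation*}
The derivatives of $W$ of order $j$ are $O_j(Z^j)$, so
$\widehat{W}(B \bc/q) \ll_j (C/(Z |\bc|))^j$. Taking $j$ large and bounding $\lambda_{\bc}(q)$ trivially,
we see that the terms with $|\bc| > C$ contribute $O(1)$. Among the other terms, let $\mathcal{N}_1$ be
the contribution of those with $K^*(\bc) = 0$, and $\mathcal{N}_2$ the contribution of those with
$K^*(\bc) \neq 0$. Lemmas \ref{dual lemma} and \ref{Deligne lemma} immediately give
\begin{equation}
\label{N1}
\mathcal{N}_1 \ll B^{8 + \eps} Q^{-2} C^{67/12}.
\end{equation}

To bound $\mathcal{N}_2$, we separate the three primes. Let $\eta$ be a fixed smooth compactly supported
function equal to $1$ on $[0, \log 16]$, and let
\begin{equation*}
\Phi_{\bc}(t) = \eta(t) e^{-7t/2} \widehat{W}(e^{-t} B \bc/Q).
\end{equation*}
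The function $\widehat{W}$ and its derivatives of order at most two are $O(1)$, and
$|B \bc/Q| \leq Z^2$. Hence $\Phi_{\bc} \ll 1$ and $\Phi_{\bc}'' \ll Z^4$, so that
$\widehat{\Phi}_{\bc}(\sigma) \ll \min \{ 1, Z^4/\sigma^2 \}$ uniformly in $\bc$. For $q \in \mathcal{Q}$, we have
\begin{equation*}
q^{-7/2} \widehat{W}(B \bc/q) = Q^{-7/2} \int_{\R} \widehat{\Phi}_{\bc}(\sigma) (q/Q)^{2 \pi i \sigma} \D \sigma.
\end{equation*}
Let $A_k(\bc, \sigma)$ be the sum of $p_k^{2 \pi i \sigma} \lambda_{\bc}(p_k)$ over the range of $p_k$. By
multiplicativity,
\begin{equation*}
\mathcal{N}_2 \ll B^8 Q^{-7/2} Z^2 \sup_{\sigma \in \R}
\sum_{\substack{|\bc| \leq C \\ K^*(\bc) \neq 0}} |A_1(\bc, \sigma) A_2(\bc, \sigma) A_3(\bc, \sigma)|.
\end{equation*}
The nonzero integer $K^*(\bc)$ has $O(1)$ prime factors larger than $M$, so lemma \ref{Deligne lemma}
shows that $A_3(\bc, \sigma) \ll M$. For the two other factors, we use the Cauchy--Schwarz inequality and
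lemma \ref{sieve lemma}. This gives
\begin{equation}
\label{N2}
\mathcal{N}_2 \ll B^8 Q^{-7/2} Z^2 M C^9.
\end{equation}
With our choice of parameters, \eqref{N1} and \eqref{N2} imply that
$\mathcal{N}_1 \ll Q^2 B^{5 - 1/10}$ and $\mathcal{N}_2 \ll Q^2 B^{5 - 17/200}$. Since $17/200 > 1/15$, the
lemma follows from \eqref{Jutila}.
\end{proof}

\section{The asymptotic formula}

We now prove Theorem \ref{Theorem HL}, for which we may assume that $B$ is large, and we then deduce
Theorem \ref{Theorem Manin}. Let $f(\alpha) = \sum_{|x| \leq B} e(\alpha x^3)$ and
\begin{equation*}
\Sigma_{\omega}(\alpha) = f(a_1 \alpha) f(a_2 \alpha) f(a_3 \alpha) S_{\omega}(\alpha), \qquad
r_{\omega}(n) = \int_0^1 \Sigma_{\omega}(\alpha) e(- \alpha n) \D \alpha.
\end{equation*}
By orthogonality, we have
\begin{equation}
\label{sandwich}
r_{\omega_-}(n) \leq r(n;B) \leq r_{\omega_+}(n).
\end{equation}

\subsection{The minor arcs}

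H\"older's inequality gives
\begin{equation*}
\int_{\mathfrak{m}} |S_{\omega}|^4 \leq
\bigg( \int_{[0,1] \setminus \mathcal{E}} |S_{\omega}|^2 \bigg)^{1/2}
\bigg( \int_{\mathfrak{m}} |S_{\omega}|^6 \bigg)^{1/2} +
\meas(\mathcal{E})^{1/3} \bigg( \int_{\mathfrak{m}} |S_{\omega}|^6 \bigg)^{2/3}.
\end{equation*}
By lemmas \ref{sixth lemma} and \ref{second lemma}, both terms are $O(B^{10 - 1/30 + \eps})$. The divisor
bound shows that $\int_0^1 |f(a_i \alpha)|^4 \D \alpha \ll B^{2 + \eps}$ (see
\cite[Lemma $2.5$]{VaughanBook}). Using H\"older's inequality again, we conclude that
\begin{equation}
\label{minor}
\int_{\mathfrak{m}} |\Sigma_{\omega}(\alpha)| \D \alpha \ll B^{4 - 1/120 + \eps}.
\end{equation}

\subsection{The major arcs}

Let $\mathcal{B} \subset [-2,2]^7$ be a box. Let $\Sigma_{\mathcal{B}}(\alpha)$ be the sum of
$e(\alpha F(\bx))$ over the integral points of $B \mathcal{B}$, and let
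$I_{\mathcal{B}}(\gamma) = \int_{\mathcal{B}} e(\gamma F(\bx)) \D \bx$. An integer $q$ attaining the minimum
in the definition of $\HH(\alpha)$ is coprime to the integer nearest to $q \alpha$. Therefore,
lemma \ref{Vaughan lemma} and \eqref{S pointwise} show that, for any $B \geq 2$,
\begin{equation}
\label{pruning}
\Sigma_{\mathcal{B}}(\alpha) \ll B^{7 + \eps} \HH(\alpha)^{-9/4} \qquad \text{if } \HH(\alpha) \leq B.
\end{equation}
Splitting into residue classes and comparing sums with integrals, we also have, for $q \leq B$,
\begin{equation}
\label{approximation}
\Sigma_{\mathcal{B}}(a/q + \beta) = B^7 \mathcal{S}(q,a) I_{\mathcal{B}}(B^3 \beta) +
O \left( q B^6 (1 + B^3 |\beta|) \right).
\end{equation}

We first use these estimates with two auxiliary values of $B$. If $B = q \geq 2$ and $\gcd(a,q) = 1$,
then $\HH(a/q) = q$, and we apply \eqref{pruning} to $\mathcal{B} = (0,1]^7$. If $|\gamma| \geq 2$ and
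$B = \gamma^4$, then $\HH(\gamma/B^3) = |\gamma|$, and we combine \eqref{pruning} with the case $q = 1$ of
\eqref{approximation}. We find that
\begin{equation}
\label{local bounds}
\mathcal{S}(q,a) \ll q^{-9/4 + \eps}, \qquad I_{\mathcal{B}}(\gamma) \ll \min \{ 1, \gamma^{-2} \}.
\end{equation}
In particular, $\mathfrak{S}(n)$ and $\mathfrak{J}(t)$ converge absolutely and are bounded.

Let $I_{\omega}$ and $\mathfrak{J}_{\omega}$ be defined as $I$ and $\mathfrak{J}$, with the weight
$\mathbf{1}_{[-1,1]^3}(x_1, x_2, x_3) w(x_4, \dots, x_7)$ in place of the indicator function of $[-1,1]^7$.
The estimates above are uniform in $\mathcal{B}$, so by averaging they hold for $\Sigma_{\omega}$ and
$I_{\omega}$.

We set $T = B^{1/8}$ and we let $\mathfrak{M} \subset \R/\Z$ be the union of the disjoint arcs
$\| \alpha - a/q \| \leq T B^{-3}$, where $q \leq T$ and $\gcd(a,q) = 1$. Outside $\mathfrak{M}$ we have
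$\HH > T$. By \eqref{measure} and \eqref{pruning}, the integral of $|\Sigma_{\omega}|$ over the set where
$T < \HH \leq B$ is $O(B^{4 + \eps} T^{-1/4})$. On $\mathfrak{M}$, which has measure $O(T^3 B^{-3})$, we use
\eqref{approximation}. The total error is $O(B^3 T^5)$ and, by \eqref{local bounds}, completing the series
and the integral costs $O(B^{4 + \eps} T^{-1/4})$. Together with \eqref{minor}, this proves that
\begin{equation*}
r_{\omega}(n) = \mathfrak{S}(n) \mathfrak{J}_{\omega}(n/B^3) B^4 + O(B^{4 - 1/120 + \eps}),
\end{equation*}
uniformly in $n$. Finally, we have $I_{\omega}(\gamma) - I(\gamma) \ll \min \{ Z^{-1}, \gamma^{-2} \}$, and thus
\begin{equation*}
\mathfrak{J}_{\omega}(t) - \mathfrak{J}(t) \ll Z^{-1/2} = B^{-1/800}.
\end{equation*}
Theorem \ref{Theorem HL} now follows from \eqref{sandwich}.

\subsection{Proof of Theorem \ref{Theorem Manin}}

By M\"obius inversion and Theorem \ref{Theorem HL},
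\begin{equation*}
N_{X,H}(B) = \frac1{2} \sum_{k \leq B^{1/4}} \mu(k) \left( r(0; B^{1/4}/k) - 1 \right) =
\frac{\mathfrak{S}(0) \mathfrak{J}(0)}{2 \zeta(4)} B + O(B^{1 - 1/3200}).
\end{equation*}
The leading constant is the Hardy--Littlewood constant of the smooth hypersurface $X$, which coincides
with Peyre's constant by \cite[Section $5$]{Peyre}.

It remains to check that it is positive. The vector $(0, \dots, 0, 1)$ is a nonsingular zero of $F$. The
absolutely convergent series $\mathfrak{S}(0)$ is the product of the $p$-adic densities of $F = 0$, and
each of them is positive by Hensel's lemma. Since $I$ is integrable, $\mathfrak{J}$ is the continuous density
of the image under $F$ of the Lebesgue measure on $[-1,1]^7$. The implicit function theorem at
$(0, \dots, 0, 1/2)$ then shows that $\mathfrak{J}(0) > 0$, and Theorem \ref{Theorem Manin} is proved.

\end{document}
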